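\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\dist}{\mbox{\rm dist}}
\newcommand{\win}{\mbox{\rm win}}
\newcommand{\Ex}{\mathbb{E}}
\def\head#1{\par\vspace{4pt}\noindent{\bf #1}.}

\begin{document}

\title{Compact Routing without the Girth Conjecture: Unconditional Lower Bounds for Labeled and Name-Independent Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A routing scheme has stretch $s$ if it delivers every packet along a walk at most $s$ times longer than a shortest path. Erd\H{o}s' girth conjecture implies that stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits of memory in an $n$-vertex network. The conjecture is known only for $k=1,2,3,5$, and for other $k$ the unconditional bound has been about $n^{1+2/(3k)}$. We show that the conjecture is not needed. For every fixed $k\geq 2$, every labeled scheme in the fixed-port model with stretch below $2k+1$ uses $\Omega(n^{1+1/k}/\log n)$ bits on some unweighted graph. This holds even with unbounded headers, and even if the source may read the whole table of the destination. It determines the optimal memory, up to polylogarithmic factors and for every constant stretch $s\ge 3$, for routing with a handshake, for roundtrip routing and for randomized routing.

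For name-independent schemes the method gives more than the conjecture does: stretch below $\lfloor 5k/2\rfloor$ forces a table of $\Omega(n^{1/k}/\log n)$ bits. The previous threshold was $2k+1$. In particular, for $k\geq 5$ no name-independent scheme has stretch $2k-1$ with tables of size $\widetilde O(n^{1/k})$. Both proofs use an encoding argument on a random regular graph.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
In a compact routing scheme every vertex holds a small table, and a packet finds its destination by consulting the tables on its way. The basic question, going back to Peleg and Upfal \cite{PU89}, is how much memory is needed for a given stretch.

The accepted answer rests on a conjecture. Erd\H{o}s \cite{Erdos} conjectured that there are graphs with $\Omega(n^{1+1/k})$ edges and girth at least $2k+2$. In such a graph, a scheme of stretch below $2k+1$ must connect two neighbors through their own edge. This leads to a lower bound of $\Omega(n^{1+1/k})$ bits \cite{TZ01,KR25}, and it is the sense in which schemes with stretch $2k-1$ and $\widetilde O(n^{1/k})$ bits per vertex are called optimal. However, the required graphs are known only for $k=1,2,3,5$. Already for stretch $7$ the girth argument gives $n^{6/5}$ bits, against the conjectured $n^{5/4}$.

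For spanners this dependence cannot be avoided, since the size lower bound for multiplicative spanners is equivalent to the conjecture. A routing scheme has a harder task than a spanner: a short detour must exist, and the packet must also \emph{find} it from local information. One may therefore look for hard instances among graphs that have many short cycles. We show that a random regular bipartite graph of degree slightly below $n^{1/k}$ is such an instance.

Our argument has a parallel in the hybrid spanner of Parter \cite{Parter14}. That construction has about $n^{1-\tau/k}$ clusters of radius $\tau$, and for each $\tau$ it pairs them with the clusters of the complementary radius $k-1-\tau$. From the path between two paired clusters it keeps only the last few edges, and an induction takes care of the rest. A similar pairing appears in our proof. At stage $\tau$ we sample about $n^{1-\tau/k}$ destinations, expose the tables within radius $k-1-\tau$ of a few sources, and examine a single edge near the end of each route. If these edges vary much with the source, then the exposed tables predict too many edges of the random graph. By induction on $\tau$, short routes to a destination must therefore follow a thin funnel for $k$ steps. Only a few sources lie within $k-1$ steps of the mouth of such a funnel.

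\subsection{Related Works}
Peleg and Upfal \cite{PU89} proved that stretch $s$ requires $\Omega(n^{1+1/(2s+4)})$ bits in total, and Gavoille and Gengler \cite{GG01} proved an $\Omega(n^2)$ bound for stretch below $3$. The girth argument \cite{TZ01,TZ05}, applied to the graphs of Lazebnik, Ustimenko and Woldar \cite{LUW95}, gives $\Omega(n^{1+2/(3k-2)})$ bits for stretch below $2k+1$ when $k$ is even, and $\Omega(n^{1+2/(3k-3)})$ when $k$ is odd. To our knowledge these are the best unconditional bounds for labeled routing when $k\notin\{1,2,3,5\}$.

Thorup and Zwick \cite{TZ01} obtained stretch $4k-5$ with tables of size $\widetilde O(n^{1/k})$, and stretch $2k-1$ after a handshake between the endpoints. The first bound was improved in \cite{Chechik13,RT15,KR25,CKLR26}. Kadria and Roditty \cite{KR25} achieved roundtrip stretch $2k-1$ with tables of size $\widetilde O(n^{1/k})$. Recently Chechik, Kadria, Lifshitz and Roditty \cite{CKLR26} achieved expected stretch $2k-1$ with tables of average size $\widetilde O(n^{1/k})$.

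In the name-independent model the packet carries only the original name of its destination. For $k=2$ this costs nothing: stretch $3$ is possible with tables of size $\widetilde O(\sqrt n)$ \cite{AGMNT08}. For general $k$, stretch $O(k)$ is possible with tables of size $\widetilde O(n^{1/k})$ \cite{AGM06b}. The best leading constant we know of is about $25.6$, or $14.62$ in expectation, with a logarithmic dependence on the aspect ratio \cite{CKLR26}. The closest earlier result to ours is due to Abraham, Gavoille and Malkhi \cite{AGM06a}. They showed, without any conjecture, that name-independent stretch below $2k+1$ requires a table of $\Omega((n\log n)^{1/k})$ bits. Their instances are weighted trees, on which labeled routing is easy.

Incompressibility of random graphs was applied to routing tables by Buhrman, Hoepman and Vit\'anyi \cite{BHV99}. Our Lemma~\ref{lem:bet} is a compression argument of a familiar kind; compare \cite{GT00}. Exposing a small part of a data structure and simulating the queries that stay inside it is the idea of cell sampling \cite{PTW10,Larsen12}. Sampling cells independently loses a factor in the exponent that grows with the number of probes. Our choice of the exposed tables avoids this loss.

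\subsection{Contributions}
All results are for the fixed-port model. In this subsection $k$, $s$ and $\varepsilon$ are constants and $n$ is a large even integer. The dependence on $k$ is polynomial and is given in Thms.~\ref{thm:lab} and~\ref{thm:ni}.

\begin{theorem}[Labeled routing]
\label{thm:main}
Let $k\geq 2$. Every labeled routing scheme with stretch less than $2k+1$ uses $\Omega(n^{1+1/k}/\log n)$ bits of tables and labels on some unweighted $n$-vertex graph. This holds even with a handshake and unbounded headers. It also holds for roundtrip stretch less than $2k+1$, and for randomized schemes with expected stretch at most $2k+1-\varepsilon$, where $\varepsilon>0$.
\end{theorem}

Together with the three schemes of stretch $2k-1$ quoted above \cite{TZ01,KR25,CKLR26}, this gives the whole tradeoff.

\begin{theorem}[Tight tradeoffs]
\label{thm:tight}
Let $s\geq 3$ be real and let $k=\lfloor (s+1)/2\rfloor$. The total memory needed on undirected $n$-vertex graphs is $\widetilde\Theta(n^{1+1/k})$ for each of the following: (1) stretch $s$ with a handshake; (2) roundtrip stretch $s$; (3) expected stretch $s$.
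\end{theorem}

\begin{theorem}[Name-independent routing]
\label{thm:mainni}
Let $k\geq 2$. Every name-independent routing scheme whose stretch, or roundtrip stretch, is less than $\lfloor 5k/2\rfloor$ has a table of $\Omega(n^{1/k}/\log n)$ bits on some unweighted $n$-vertex graph.
\end{theorem}

Applying Thm.~\ref{thm:mainni} with $k-1$ shows that name-independent tables of size $\widetilde O(n^{1/k})$ force roundtrip stretch at least $\lfloor 5(k-1)/2\rfloor$. For $k\geq 5$ this exceeds the value $2k-1$ that labeled schemes achieve \cite{KR25}. So the agreement between the two models at $k=2$ does not persist.

\subsection{Preliminaries}
\head{Networks}
A network is a connected simple unweighted graph $G$ on $V=\{1,\ldots,n\}$. The number of a vertex is its \emph{name}. The edges at a vertex $x$ carry the port numbers $1,\ldots,\deg(x)$. In the \emph{fixed-port} model this numbering is part of the input.

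\head{Labeled schemes}
Given a network, a scheme assigns to each vertex $x$ a binary string $M(x)$, its \emph{memory}, which contains both its table and its label. A packet from $u$ to $v$ is steered by a \emph{routing function}. This function may depend on $n$ and $k$, but not on the network. Its input consists of $v$, $M(v)$ and the full history of the packet, namely the names, degrees and memories of all vertices visited so far and the ports used. Its output is the next port. The packet is delivered when it first reaches $v$, and a route that never reaches $v$ has infinite length.

Access to the history subsumes headers of any length. Access to $M(v)$ subsumes a \emph{handshake}, by which we mean that the initial header may depend on the tables of both endpoints.

\head{Name-independent schemes}
Here the routing function receives $v$ and the history, but not $M(v)$.

\head{Stretch}
Let $\ell(u,v)$ be the length of the route from $u$ to $v$. The \emph{stretch} is the maximum of $\ell(u,v)/\dist(u,v)$ over all networks and all $u\neq v$. For the \emph{roundtrip stretch}, replace $\ell(u,v)$ by $(\ell(u,v)+\ell(v,u))/2$. For the \emph{expected stretch}, replace it by its expectation over the coins of the scheme, which may be used both in preprocessing and in routing.

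\subsection{Notation}
Logarithms are to base $2$. A \emph{pair} is an ordered pair $(u,v)$ of distinct vertices, with source $u$ and destination $v$. Its route is written $x_0=u,x_1,x_2,\ldots$, and the pair is \emph{$t$-fast} if $\ell(u,v)\leq t$. A list is encoded by writing $1$ before each item and $0$ at the end. From here on, all constants hidden in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.

\paragraph{Organization.}
Sec.~\ref{sec:lab} defines the random network and proves Thms.~\ref{thm:main} and~\ref{thm:tight}. Sec.~\ref{sec:ni} uses the same network to prove Thm.~\ref{thm:mainni}.

\section{Labeled routing}
\label{sec:lab}
Let $k\geq 2$, let $\eta\in(0,1]$ and let $n$ be even. Put
\begin{equation}
\label{eq:par}
b=\frac{k^2\log n}{\eta}~,\qquad D=\left\lfloor \frac{n^{1/k}}{b}\right\rfloor~,\qquad S=\frac{\eta D}{k}~.
\end{equation}
We assume throughout that $S\geq 8\log^2 n$, which holds for fixed $k$ and $\eta$ once $n$ is large. Then $S=\Theta(\eta^2n^{1/k}/(k^3\log n))$, and
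\begin{equation}
\label{eq:facts}
(Db)^k\leq n~,\qquad k\leq\log n\leq S\leq D~,\qquad D\geq 8k/\eta~,\qquad b\geq 4~.
\end{equation}

\begin{theorem}
\label{thm:lab}
There is a distribution over bipartite $n$-vertex graphs $G$ with port numbers such that, for every routing function, the following holds with probability $1-O(\eta)$. The graph $G$ is connected, and under every memory assignment with $\sum_x|M(x)|\leq nS/4$, only an $O(\eta)$ fraction of the adjacent pairs are $(2k-1)$-fast.
\end{theorem}

We first derive the results of the introduction.

\head{Proof of Theorems \ref{thm:main} and \ref{thm:tight}}
For a deterministic scheme, take $\eta$ to be a constant so small that the probability in Thm.~\ref{thm:lab} is positive and the fraction is below $1/2$. If the scheme uses at most $nS/4$ bits on the resulting graph, then some edge is $(2k-1)$-fast in neither direction. A walk between neighbors in a bipartite graph has odd length, so both routes have length at least $2k+1$. This bounds both the stretch and the roundtrip stretch from below.

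For a randomized scheme, assume $\varepsilon\le 1$ and take $\eta=c\varepsilon/k$ with a small constant $c$. Fixing the coins fixes a routing function, and the coins are independent of $G$. By averaging, there is a network $G$ for which the conclusion of Thm.~\ref{thm:lab} holds with probability $1-O(\eta)$ over the coins. Suppose that the expected memory on $G$ is at most $\eta nS/4$. By Markov's inequality it exceeds $nS/4$ with probability at most $\eta$. A uniformly random adjacent pair is then $(2k-1)$-fast with probability $O(\eta)$. Hence some adjacent pair has expected route length at least $(1-O(\eta))(2k+1)>2k+1-\varepsilon$.

Thm.~\ref{thm:tight} follows because $2k-1\leq s<2k+1$.
\qed

\paragraph{The construction.}
Split $V$ into two fixed sides $A$ and $B$ of size $n/2$. For each \emph{color} $i\in\{1,\ldots,D\}$, draw a uniformly random perfect matching between $A$ and $B$, independently of the others. Let $\widehat G$ be the resulting edge-colored $D$-regular multigraph. The graph $G$ keeps, from each class of parallel edges, the edge of smallest color. A color is \emph{lost} at $x$ if the edge of that color at $x$ was discarded. The ports at $x$ are numbered in increasing order of color. Note that a ball of radius $\rho$ contains at most $2D^{\rho}$ vertices.

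\begin{lemma}
\label{lem:basic}
With probability $1-O(\eta)$, the graph $G$ is connected and at most $\log n$ colors are lost at each vertex. In that case $G$ has at least $nD/4$ edges.
\end{lemma}
\begin{proof}
Let $N=n/2$. Every component has equally many vertices on the two sides. So the probability that $G$ is disconnected is at most $\sum_{1\le j\leq N/2}\binom{N}{j}^{2-D}\leq 1/n$.

Given the matchings of smaller colors, a color is lost at $x$ with probability at most $2D/n$. For $L=\lfloor\log n\rfloor+1$, the probability that $L$ colors are lost at $x$ is thus at most $(2D^2/n)^L\leq (2/b^2)^L\leq n^{-3}$. A union bound and $1/n\leq\eta$ give the first claim. The second holds since $\log n\le D/2$.
\qed
\end{proof}

The \emph{record} of a vertex $x$ consists of its name, the list of bits of $M(x)$, and the list of colors lost at $x$. Under Lemma~\ref{lem:basic}, its length is at most
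\begin{equation}
\label{eq:record}
2|M(x)|+4\log^2 n~\leq~ 2|M(x)|+S/2~.
\end{equation}
The record determines the degree of $x$ and the correspondence between ports and colors at $x$. Hence the color of the edge $(x_j,x_{j+1})$ on a route to $v$ is determined by the records of $v,x_0,\ldots,x_j$ and the colors used earlier. This lets us simulate routes from records.

\paragraph{Analysis.}
Our tool is that a short string cannot predict many hidden edges of $\widehat G$. A \emph{window} $(Z,R)$ consists of a nonempty subset $Z$ of one side and a set $R$ of colors. An edge of $\widehat G$ is \emph{hidden} if it has an endpoint in $Z$ and a color in $R$. All other edges are \emph{visible}. A \emph{bet} is a triple $(i,z,y)\in R\times Z\times V$, and it \emph{wins} if $\{z,y\}$ is an edge of color $i$ in $\widehat G$. Distinct winning bets correspond to distinct edges.

A \emph{decoder} is any function that maps a window, the visible edges with their colors, and a binary string $w$ to a set $X$ of bets. Let $\win(X)$ be the number of winning bets in $X$.

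\begin{lemma}
\label{lem:bet}
Fix a decoder and a distribution over windows. With probability at least $1-3/D$ over $\widehat G$, every string $w$ satisfies
\[
\Ex[\win(X)]~\leq~ 15\,\Ex\big[\,|X|/|Z|\,\big]+2|w|+D~,
\]
where the expectations are over the window only.
\end{lemma}
\begin{proof}
Fix a window, let $m=|Z|$, and condition on the visible edges. For each color in $R$, the hidden edges form a uniformly random bijection between $Z$ and a known set of $m$ vertices. These bijections are independent. Any $q$ distinct bets of one color all win with probability either $0$ or $(m-q)!/m!$. The latter is at most $(e/m)^q$, since $m!/(m-q)!\geq (m!)^{q/m}\geq (m/e)^q$. By independence, the bound $(e/m)^q$ holds for any $q$ distinct bets.

For a fixed $w$ the set $X$ is now fixed. For an integer $q\geq \max\{1,15|X|/m\}$,
\[
\Pr[\win(X)\geq q]~\leq~\binom{|X|}{q}\Big(\frac em\Big)^q~\leq~\Big(\frac{e^2|X|}{qm}\Big)^q~\leq~ 2^{-q}~.
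\]
Let $\xi$ be the maximum of $0$ and of $\win(X)-15|X|/m-2|w|$ over all $w$. For $a>0$, a union bound gives $\Pr[\xi>a]\leq\sum_w 2^{-2|w|-a}=2^{1-a}$. So for every window, the expectation of $\xi$ over $\widehat G$ is at most $2/\ln 2<3$. By Markov's inequality, with probability at least $1-3/D$ over $\widehat G$, the average of $\xi$ over the window is at most $D$. This implies the claim for all $w$ at once.
\qed
\end{proof}

We use two distributions. In a \emph{color window}, $Z=A$ and each color joins $R$ independently with probability $1/(6k)$. In a \emph{vertex window}, $R$ contains all colors, a side is chosen uniformly, and $Z$ is a uniformly random subset of that side of size $\lfloor n/(12k)\rfloor$.

\begin{observation}
\label{obs:window}
A vertex window satisfies $15/|Z|\leq 360k/n$. Given a vertex $y$ and at most $3k$ other vertices, with probability at least $1/(48k)$ the set $Z$ contains $y$ and none of the others.
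\end{observation}
\begin{proof}
We have $\Pr[y\in Z]=|Z|/n\geq 1/(24k)$. Given $y\in Z$, any other vertex lies in $Z$ with probability at most $2|Z|/n\leq 1/(6k)$.
\qed
\end{proof}

Now fix the routing function. Each of the proofs of Lemmas~\ref{lem:transfer}, \ref{lem:funnel} and~\ref{lem:ni} describes one decoder. These three decoders depend only on the routing function and on $n,k,\eta$. They return no bets on malformed strings, and they drop any triple that is not a legal bet. Call $\widehat G$ \emph{typical} if it satisfies Lemma~\ref{lem:basic}, and satisfies Lemma~\ref{lem:bet} for the three decoders with their windows. This has probability $1-O(\eta)$.

For the rest of this section, fix a typical $\widehat G$ and a memory assignment with $\sum_x|M(x)|\leq nS/4$. By Eq.~(\ref{eq:record}), the records have total length at most $nS$. Since Lemma~\ref{lem:bet} holds for all strings, we may choose $w$ depending on the graph and the memory, and we may average over a random choice of $w$.

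The first step shows that the scheme cannot serve adjacent pairs much better than it serves arbitrary pairs.

\begin{lemma}
\label{lem:transfer}
Let $t\leq 3k$. If there are $fn^2$ pairs that are $t$-fast, then the fraction $g$ of adjacent pairs that are $t$-fast is $O(f+\eta)$.
\end{lemma}
\begin{proof}
Use a color window. Let $w$ consist of $t$ and all the records, so $|w|=O(nS)$. For every pair $(u,v)$ on opposite sides, the decoder simulates the route for at most $t$ steps. If the packet is delivered using only visible edges, the decoder bets on $\{u,v\}$ in every color of $R$. If the simulation stops because it requires a color $i\in R$, the decoder bets on $\{u,v\}$ in color $i$ only. Thus $|X|\leq fn^2|R|+n^2$.

At least $gnD/4$ edges of $G$ are $t$-fast in some direction. Consider such an edge, with color $i$, and its fast route. With probability at least $1/(12k)$, the set $R$ contains $i$ and no other color of this route. In that event the simulation either delivers the packet or stops at color $i$, and in both cases the decoder wins a bet on the edge. By Lemma~\ref{lem:bet},
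\[
\frac{gnD}{48k}~\leq~\frac{30}{n}\Big(\frac{fn^2D}{6k}+n^2\Big)+O(nS)~.
\]
Hence $g\leq 240f+O(kS/D)=O(f+\eta)$.
\qed
\end{proof}

The next lemma is the heart of the paper. We state it for sets of targets, because Sec.~\ref{sec:ni} needs this form. For Thm.~\ref{thm:lab}, only the case $r=k$ and $Y(v)=\{v\}$ is used.

\begin{lemma}
\label{lem:funnel}
Let $1\leq r\leq k$ be an integer and let $\nu=n/(Db)^r$. Let $Y(v)\subseteq V$, for $v\in V$, be sets such that each vertex belongs to at most $\nu$ of them. Then only $O(\eta)n^2$ pairs $(u,v)$ have a route that visits $Y(v)$ within its first $2r-1$ steps.
\end{lemma}
\begin{proof}
Note that $\nu\geq 1$ and $\sum_v|Y(v)|\leq n\nu$. The number of pairs with $\dist(u,Y(v))\leq r$ is at most $2D^rn\nu\leq 2n^2/b=O(\eta)n^2$. This proves the lemma for $r=1$, so assume $r\geq 2$. Let $F_0$ be the set of pairs counted by the lemma that have $\dist(u,Y(v))>r$.

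\head{Tracing a route backwards}
For $(u,v)\in F_0$ we define vertices $y_\tau=y_\tau(u,v)$, for $0\leq\tau\leq r$. Let $y_0$ be the first vertex of $Y(v)$ on the route. Given $y_\tau$, let $T_\tau$ be the time of the \emph{first} visit to $y_\tau$, and let $y_{\tau+1}=x_{T_\tau-1}$. Then $T_{\tau+1}<T_\tau$ and $\dist(y_\tau,Y(v))\leq\tau$. Since $T_\tau\geq\dist(u,y_\tau)$, we get
\begin{equation}
\label{eq:times}
r+1-\tau~\leq~ T_\tau~\leq~ 2r-1-\tau~.
\end{equation}
In particular $T_\tau\geq 1$, so the definition is valid.

\head{The funnel}
Let $h_\tau=\nu Sb^\tau$. We define sets of pairs $F_0\supseteq F_1\supseteq\cdots\supseteq F_r$ and vertex sets $H_\tau(v)$ such that
\begin{equation}
\label{eq:inv}
\sum_v|H_\tau(v)|\leq nh_\tau~,\qquad\mbox{and}\qquad y_\tau(u,v)\in H_\tau(v)\mbox{~~for all }(u,v)\in F_\tau~.
\end{equation}
Start with $H_0(v)=Y(v)$. Put $y$ in $H_{\tau+1}(v)$ if at least $n/h_{\tau+1}$ sources $u$ satisfy $(u,v)\in F_\tau$ and $y_{\tau+1}(u,v)=y$. Let $F_{\tau+1}$ consist of the pairs of $F_\tau$ with $y_{\tau+1}(u,v)\in H_{\tau+1}(v)$. As $|H_{\tau+1}(v)|\leq h_{\tau+1}$, Eq.~(\ref{eq:inv}) is maintained.

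By Eq.~(\ref{eq:times}), each $(u,v)\in F_r$ has $\dist(u,H_r(v))\leq r-1$. Therefore
\[
|F_r|~\leq~ 2D^{r-1}\cdot nh_r~=~2n^2S/D~\leq~\eta n^2~.
\]
It remains to prove, for each $0\leq\tau<r$, that $\Lambda=F_\tau\setminus F_{\tau+1}$ has size $O(\eta/k)n^2$.

\head{Sampling}
Form a set $U_0$ of sources and a set $V_0$ of destinations, making all choices independently. Each vertex joins $U_0$ with probability $\alpha$ and joins $V_0$ with probability $\beta$, where
\[
\alpha=\frac{h_{\tau+1}}{4n}~,\qquad\beta=\frac{1}{8\nu D^\tau}~.
\]
Here $\alpha\leq 1$ because $h_r=nS/D^r\leq n$. Call $(u,v)\in\Lambda$ \emph{isolated} if $u\in U_0$, $v\in V_0$, and
\begin{description}
\item{(I1)} no $v'\in V_0\setminus\{v\}$ has $\dist(y_\tau(u,v),Y(v'))\leq\tau$;
\item{(I2)} no $u'\in U_0\setminus\{u\}$ has $(u',v)\in F_\tau$ and $y_{\tau+1}(u',v)=y_{\tau+1}(u,v)$.
\end{description}
Condition (I1) excludes at most $2D^\tau\nu$ destinations. Condition (I2) excludes fewer than $n/h_{\tau+1}$ sources, because $(u,v)\notin F_{\tau+1}$. So each condition fails with probability at most $1/4$, independently of whether $u\in U_0$ and $v\in V_0$. The expected number of isolated pairs is thus at least $\alpha\beta|\Lambda|/2$.

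Distinct isolated pairs have distinct directed edges $(y_{\tau+1},y_\tau)$. Indeed, if two of them share this edge, then (I1) forces the same destination, and (I2) then forces the same source.

\head{The decoder}
Use a vertex window. The string $w$ contains $r$ and $\tau$, the list $U_0$, the record of $v$ and the list $H_\tau(v)$ for each $v\in V_0$, and the records of all vertices within distance $r-1-\tau$ of $U_0$. A given vertex is in the last group with probability at most $2\alpha D^{r-1-\tau}$. Since $h_\tau\geq S\ge\log n$,
\begin{equation}
\label{eq:w}
\Ex|w|=O\big(\log n+\beta nh_\tau\log n+\alpha nSD^{r-1-\tau}\big)~.
\end{equation}
For each pair $(u,v)\in U_0\times V_0$, the decoder simulates the first $r-\tau$ steps of the route. It has all the records needed for this. If the route ends earlier or meets a hidden edge, the pair is skipped. Otherwise the decoder knows $x_{r-\tau}$. It then places the bet $(i,z,y)$ for every color $i$, every $z\in H_\tau(v)\cap Z$, and every $y$ that is reachable from $x_{r-\tau}$ by at most $r-2$ visible edges. By Eq.~(\ref{eq:inv}),
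\begin{equation}
\label{eq:X}
\Ex|X|~\leq~\alpha n\cdot\beta nh_\tau\cdot 2D^{r-1}~.
\end{equation}

Consider an isolated pair. The vertices $x_0,\ldots,x_{T_\tau-1}$ all differ from $y_\tau$. By Obs.~\ref{obs:window}, with probability at least $1/(48k)$ the set $Z$ contains $y_\tau$ and none of them. In that event the route is visible up to $x_{T_\tau-1}=y_{\tau+1}$. By Eq.~(\ref{eq:times}), the simulation then reaches $x_{r-\tau}$, and $y_{\tau+1}$ comes at most $r-2$ steps later. Since $y_\tau\in H_\tau(v)$, the decoder wins a bet on the edge $(y_{\tau+1},y_\tau)$. These bets are distinct for distinct isolated pairs.

\head{Counting}
Apply Lemma~\ref{lem:bet} and average over $U_0$ and $V_0$. This gives
\[
\frac{\alpha\beta|\Lambda|}{96k}~\leq~\frac{360k}{n}\,\Ex|X|+2\,\Ex|w|+D~.
\]
Substitute Eqs.~(\ref{eq:w}) and~(\ref{eq:X}), use $\log n\leq D$, and divide by $\alpha\beta n^2$:
\[
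\frac{|\Lambda|}{kn^2}~=~O\left(\frac{kh_\tau D^{r-1}}{n}+\frac{h_\tau\log n}{h_{\tau+1}}+\frac{\nu SD^{r-1}}{n}+\frac{\nu D^{\tau+1}}{nh_{\tau+1}}\right)~.
\]
Recall that $\nu D^r/n=b^{-r}$, $S\leq D$ and $\tau\leq r-1$. Hence the four terms are at most $k/b$, $(\log n)/b$, $1/b$ and $1/b$, respectively. As $k\le \log n$, we conclude that $|\Lambda|=O(k\log n/b)\,n^2=O(\eta/k)\,n^2$.
\qed
\end{proof}

\head{Proof of Theorem \ref{thm:lab}}
Apply Lemma~\ref{lem:funnel} with $r=k$ and $Y(v)=\{v\}$, which is allowed since $\nu\geq 1$. It shows that only $O(\eta)n^2$ pairs are $(2k-1)$-fast. Now apply Lemma~\ref{lem:transfer}.
\qed

\section{Name-independent routing}
\label{sec:ni}
We keep the parameters of Eq.~(\ref{eq:par}) and the random graph of Sec.~\ref{sec:lab}.

\begin{theorem}
\label{thm:ni}
Let $t=\lfloor 5k/2\rfloor-1$. For every name-independent routing function, the following holds with probability $1-O(\eta)$. The graph $G$ is connected, and under every memory assignment with $\max_x|M(x)|\leq S/4$, only an $O(\eta)$ fraction of the adjacent pairs are $t$-fast.
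\end{theorem}

For a small constant $\eta$ this gives an edge whose two routes both have length at least $\lfloor 5k/2\rfloor$, which proves Thm.~\ref{thm:mainni}.

The idea is to look at the vertex that the packet reaches after $k-1$ steps. By Lemma~\ref{lem:funnel}, this vertex typically handles about $\sqrt n$ different destinations or more. The tables within distance about $k/2$ from it are too small to locate so many destinations. So after about $3k/2$ steps the packet is still far from its destination, and it needs more than $k$ further steps.

\paragraph{Analysis.}
Fix a typical $\widehat G$ and a memory assignment with $\max_x|M(x)|\leq S/4$. By Eq.~(\ref{eq:record}), every record has length at most $S$. Lemmas~\ref{lem:transfer} and~\ref{lem:funnel} still apply, and $t\leq 3k$. Thm.~\ref{thm:ni} therefore follows from Lemma~\ref{lem:transfer} and the next lemma.

\begin{lemma}
\label{lem:ni}
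Only $O(\eta)n^2$ pairs are $t$-fast.
\end{lemma}
\begin{proof}
Let $r=\lceil k/2\rceil$, $\nu=n/(Db)^r$ and $j=2k-1-r$. Then $t=j+k$ and $2r-1\geq k-1$. Also $r\leq k-1$ and $\nu\geq (Db)^{k-r}$, so
\begin{equation}
\label{eq:nu}
D~\leq~ D^{k-r}~\leq~\nu/b~.
\end{equation}

\head{Choosing a checkpoint}
If a route makes at least $k-1$ steps, call $x_{k-1}$ its \emph{checkpoint}. Let $\mu(c,v)$ be the number of sources whose route to $v$ has checkpoint $c$, and let $\mu(c)=\sum_v\mu(c,v)$. Define
\[
Y(v)=\{c ~\mid~ \mu(c,v)>\mu(c)/\nu\}~.
\]
Each vertex lies in at most $\nu$ of these sets. By Lemma~\ref{lem:funnel}, only $O(\eta)n^2$ pairs $(u,v)$ have their checkpoint in $Y(v)$. In addition, at most $2D^kn=O(\eta)n^2$ pairs are at distance at most $k$.

Call $(u,v)$ \emph{good} if it is $t$-fast, $\dist(u,v)>k$, and its checkpoint is outside $Y(v)$. Let $\delta n^2$ be the number of good pairs. It suffices to show that $\delta=O(\eta)$, so assume $\delta\geq\eta$. Let $g(c)$ be the number of good pairs with checkpoint $c$. Since $\sum_c(\mu(c)+n)\leq 2n^2$, some vertex $c$ satisfies
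\begin{equation}
\label{eq:c}
g(c)~\geq~\frac{\delta}{2}\,(\mu(c)+n)~.
\end{equation}
Fix this $c$, and note that $\mu(c)\geq g(c)\geq\eta n/2$.

\head{Sampling}
Let $\alpha=\nu/(2\mu(c))$, so that $\alpha\leq\nu/(\eta n)\leq 1$. Form $U_0$ by taking, independently with probability $\alpha$, each vertex that has a walk of length $k-1$ to $c$. A good pair $(u,v)$ with checkpoint $c$ is \emph{isolated} if $u\in U_0$ and no other source in $U_0$ has checkpoint $c$ on its route to $v$. Since $\mu(c,v)\leq\mu(c)/\nu$, this has probability at least $\alpha/2$. By Eq.~(\ref{eq:c}), the expected number of isolated pairs is at least $\alpha g(c)/2\geq\delta\nu/8$. Isolated pairs have distinct destinations.

\head{The decoder}
Use a vertex window. Let $Q$ contain every vertex on a walk of length $k-1$ from $U_0$ to $c$, and every vertex within distance $k-r-1$ of $c$. At most $D^{k-1}$ walks of length $k-1$ end at $c$, so $\Ex|Q|\leq k\alpha D^{k-1}+2D^{k-r-1}$. The string $w$ contains $c$, the list $U_0\subseteq Q$, and the records of $Q$. We have $k\alpha D^k\leq k\nu/(\eta b^2)\leq\nu/b$. Together with $S\le D$ and Eq.~(\ref{eq:nu}), this gives
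\[
\Ex|w|~=~O(S\cdot\Ex|Q|)~=~O(k\alpha D^k+D^{k-r})~=~O(\nu/b)~.
\]

For every $u\in U_0$ and every $v\in Z\setminus\{u\}$, the decoder simulates the route from $u$ to $v$ for at most $j$ steps. It stops early if the route ends, if a record is missing, or if the next edge is hidden. It needs no record of $v$, because the scheme is name-independent. If the simulated part has $x_{k-1}=c$, let $x$ be the last vertex reached. The decoder places the bet $(i,v,y)$ for every color $i$ and every $y$ that is reachable from $x$ by at most $k-1$ visible edges. In expectation, at most $\alpha\mu(c)=\nu/2$ pairs lead to bets. Hence $\Ex|X|\leq\nu D^k\leq\nu n/b^2$.

Consider an isolated pair, with route $x_0,\ldots,x_T=v$, where $k<T\leq t$. By Obs.~\ref{obs:window}, with probability at least $1/(48k)$ the set $Z$ contains $v$ and none of $x_0,\ldots,x_{T-1}$. Every vertex of the route with index at most $j-1$ lies in $Q$, because $j-1-(k-1)=k-r-1$. So in this event the simulation passes through $c$ and stops at $x_{\min\{j,T-1\}}$. The vertex $x_{T-1}$ is at most $t-1-j=k-1$ visible steps further. Hence the decoder wins a bet on the last edge of the route. These bets are distinct, since the destinations are distinct.

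\head{Counting}
Lemma~\ref{lem:bet}, averaged over $U_0$, and Eq.~(\ref{eq:nu}) give
\[
\frac{\delta\nu}{384k}~\leq~\frac{360k}{n}\,\Ex|X|+2\,\Ex|w|+D~=~O(\nu/b)~.
\]
Therefore $\delta=O(k/b)=O(\eta)$.
\qed
\end{proof}

\section{Conclusion}
The memory lower bound that the girth conjecture predicts for compact routing holds unconditionally, up to a factor of $O(\log n)$ for fixed $k$. For name-independent routing the true tradeoff is strictly worse than that prediction. Our proofs use the fact that a packet reads only the memories of its destination and of the vertices it visits. They say nothing about the conjecture itself, or about spanners and centralized distance oracles.

Lemma~\ref{lem:transfer} relies on fixed ports, and we do not know whether Thm.~\ref{thm:main} holds when the scheme may choose the port numbers. The leading constant for name-independent stretch also remains undetermined: it lies between our $5/2$ and the value of about $25.6$ in \cite{CKLR26}.

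\end{document}
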